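\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\sfM}{\mathsf M}
\newcommand{\sfS}{\mathsf S}
\newcommand{\sfP}{\mathsf P}
\newcommand{\bq}{\mathbf q}
\newcommand{\bfm}{\mathbf m}
\newcommand{\re}{\mathrm e}
\newcommand{\ro}{\mathrm o}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}

\title{Counting meanders, stamp foldings and plane curves\\ in subexponential time}
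\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A meander is a simple loop in the plane which crosses a line $2n$ times, viewed up to deformation. No formula is known for the number of meanders, and the existing algorithms for computing it take time exponential in $n$. The same holds for the number of ways to fold a strip of $n$ stamps, and for the number of plane curves with $n$ self-crossings.

We show that all three numbers can be computed deterministically in time $2^{O(\sqrt n)}$, or in polynomial space and time $2^{O(\sqrt n\log n)}$. After $2^{O(\sqrt n)}$ steps of preprocessing, one can also draw exactly uniform meanders and stamp foldings in expected polynomial time. Our starting point is an observation of Ang and Gwynne: a winding function turns the requirement that a family of arcs form a single curve into a local condition. We then prove that any model with finitely many local states can be summed over \emph{all} bounded degree planar maps with $n$ vertices in time $2^{O(\sqrt n)}$.
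\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A \textbf{meander} of order $n$ is a simple loop which crosses a fixed line at $2n$ points, considered up to deformation. Meanders appear in the work of Poincar\'e and were named by Arnold~\cite{Arn88}. They model the compact foldings of a closed polymer~\cite{DGG97}. Their number $\sfM_n$ is conjectured to behave like $CA^nn^{-\alpha}$ with $\alpha=(29+\sqrt{145})/12$~\cite{DGG00}, and large uniform meanders are conjectured to converge to a Liouville quantum gravity surface decorated by two independent SLE$_8$ curves~\cite{BGS22}.

The \textbf{stamp folding problem}, stated by Lucas in 1891~\cite{Luc91}, asks for the number of ways to fold a strip of $n$ stamps into a single pile. It is the analog of the meander problem for a curve with two free ends; see~\cite{Leg13} for a survey. A third classical problem of this kind is to count the \textbf{plane curves} with $n$ self-crossings~\cite{GD98,SZ04}.

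When no formula is available, it is natural to ask how quickly the $n$th term of a sequence can be computed~\cite{Wil82,Pak18}. For meanders and stamp foldings this question is recorded by Sloane~\cite[Section 6]{Slo02}, who discusses the exponential time algorithms of Koehler~\cite{Koe68}, of Knuth and Pratt, and of Reeds. Jensen~\cite{Jen00} obtained a much smaller exponential rate with a transfer matrix. His algorithm sweeps along the line and remembers how the strands which cross the sweep are connected, and there can be order $n$ such strands. Jacobsen and Zinn-Justin~\cite{JZ02} gave a transfer matrix for plane curves. At present $\sfM_n$ has been tabulated for $n\le 38$ (see~\cite{Arg26}). To our knowledge, no algorithm with running time $2^{o(n)}$ was known for any of the three sequences, or for drawing an exactly uniform meander. For instance, the simulations in~\cite{BGS22} use the Markov chain of~\cite{HT11}.

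In this paper we show that these problems do not require exponential time. Each of them can be solved in time $2^{O(\sqrt n)}$; see Theorems~\ref{thm-count}, \ref{thm-sample} and~\ref{thm-curves}. We do not decide whether polynomial time is possible (Problem~\ref{prob-poly}).

Running times of this form are familiar for problems on one \emph{given} planar graph, where they come from small separators~\cite{LT80,DPBF10,CM22}. The recent paper~\cite{CDDV26} uses bounds on $\sfM_n$ to improve the constants in such algorithms. Our situation is different because the graph itself is being summed over. We must choose a separator in each of exponentially many graphs, in such a way that the choice can be verified from the pieces and no graph is counted twice. The closest earlier results that we know of are those of Marx and Miltzow~\cite{MM16}, who count the triangulations of a given set of $n$ points in time $n^{O(\sqrt n)}$, and of Zbarsky~\cite{Zba19}, who counts self-avoiding walks on a planar lattice in time $2^{O(\sqrt{n\log n})}$. See also Nederlof~\cite{Ned19}. In these works the objects live in a fixed point set or graph.

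The idea which makes meanders accessible comes from the work of Ang and Gwynne~\cite{AG23} on SLE and Liouville quantum gravity with mismatched parameters. They show in~\cite[Appendix B]{AG23} that the upper and lower halves of a uniform meander become independent once its \textbf{winding function} is known. The reason is that the tangent to a simple loop turns by $\pm2\pi$, so a consistent winding function leaves no room for extra loops. Ang and Gwynne cut the meander along the whole line. We use the same principle along a recursive family of cuts, each of which meets only $O(\sqrt n)$ edges.

\subsection{Arc diagrams, plane curves and local models}

\subsubsection{Arc diagrams}

A partial matching of a linearly ordered set is \textbf{non-crossing} if it has no two pairs $\{i,j\}$ and $\{i',j'\}$ with $i<i'<j<j'$.

\begin{defn}\label{def-diagram}
An \textbf{arc diagram} of size $n$ is a pair of non-crossing partial matchings of $\{1,\dots,n\}$. We draw the pairs of the first as semicircles above $\R$ and those of the second as semicircles below $\R$, and call them upper and lower \textbf{arcs}. Each connected component of the diagram is a loop or a path (possibly a single point).
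\end{defn}

Let $\sfM_{n,j}$ be the number of arc diagrams of size $2n$ which consist of $j$ loops and no paths. These are the \textbf{meandric systems}. The meanders are those with $j=1$, so $\sfM_n=\sfM_{n,1}$.

A \textbf{stamp folding} of size $n$ is a permutation $\pi$ of $\{1,\dots,n\}$ such that the pairs $\{\pi(i),\pi(i+1)\}$ with $i$ odd are non-crossing, and so are those with $i$ even. Let $\sfS_n$ be the number of stamp foldings. The numbers $\sfS_n/n$ count \textbf{semi-meanders}; see~\cite{Leg13}.

\subsubsection{Plane curves}

By a \textbf{map} we mean a finite connected graph, with self-loops and multiple edges allowed, embedded in the oriented sphere and equipped with a distinguished \textbf{root corner}. Maps are considered up to orientation-preserving homeomorphism. The vertex at the root corner is the \textbf{root} $\rho$. The \textbf{size} of a map is its number of non-root vertices, and $\dist(v)$ is the graph distance from $\rho$ to $v$. The map with no edges has one corner and one face.

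\begin{defn}\label{def-curve}
A map is \textbf{quartic} if its root has degree $2$ and its other vertices have degree $4$. Going straight across every vertex splits the edges of a quartic map into closed curves, called \textbf{strands}. We let $\sfP_n$ be the number of quartic maps of size $n$ with a single strand.
\end{defn}

Placing the root at infinity shows that $\sfP_n$ counts the topological types of generic oriented plane curves from $\infty$ to $\infty$ with $n$ double points. This is the sequence $2,8,42,260,\dots$ studied in~\cite{GD98,JZ02,SZ04}.

\subsubsection{Local models on planar maps}

\begin{defn}\label{def-model}
A \textbf{local model} consists of the following data.
\begin{itemize}
\item A finite set of \textbf{colors}, with an involution $c\mapsto\ol c$ called conjugation.
\item A finite commutative monoid $(\Gamma,+,0)$ of \textbf{labels}, and a face weight $u:\Gamma\to\Z$.
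\item Integers $\Delta\ge1$ and $b\geq 0$, and for each tile $t$ a weight $\wt(t)\in\Z$ and a \textbf{charge} $\bq(t)\in\Z_{\ge0}^b$. Here a \textbf{tile} is a cyclic word $c_1g_1\cdots c_dg_d$ in which colors $c_i$ alternate with labels $g_i$ and $1\le d\le\Delta$.
\end{itemize}
A \textbf{configuration} is a map with a color on each half-edge and a label on each corner, such that the two halves of each edge have conjugate colors, each non-root vertex has degree at most $\Delta$, and there is no self-loop at the root.
\end{defn}

Reading counterclockwise around a non-root vertex $v$ of a configuration $M$ gives a tile $t_v$. For a face $f$, let $g_f$ be the sum of the labels of its corners. The weight and the charge of $M$ are
\begin{equation}\label{eq-weight}
\wt(M)=\prod_{v\ne\rho}\wt(t_v)\prod_f u(g_f),\qquad \bq(M)=\sum_{v\ne\rho}\bq(t_v).
\end{equation}

The root plays the role of a boundary. A \textbf{boundary word} is a word $w=g_0c_1g_1\cdots c_pg_p$ in which labels alternate with colors, and its length is $|w|=p\ge0$. For $p\geq1$, let $\cM(w)$ be the set of configurations with the following properties. Counterclockwise from the root corner, the half-edges at $\rho$ have colors $c_1,\dots,c_p$; the corner between the $i$th and $(i+1)$st of them has label $g_i$; and the root corner has label $g_0+g_p$. For $p=0$, the only element of $\cM(w)$ is the map with no edges, with its corner labeled $g_0$. We set
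\[
Z_w(n,\bq)=\sum\bigl\{\wt(M): M\in\cM(w)\text{ has size $n$ and charge $\bq$}\bigr\}.
\]
This vanishes unless the entries of $\bq$ are $O(n)$.

\subsection{Main results}

Running times refer to a random access machine, and arithmetic is charged according to bit length.

\begin{thm}\label{thm-count}
The numbers $\sfM_n$, $\sfS_n$ and $\sfM_{n,1},\dots,\sfM_{n,n}$ can be computed deterministically in time $2^{O(\sqrt n)}$. They can also be computed in polynomial space and time $2^{O(\sqrt n\log n)}$.
\end{thm}

\begin{thm}\label{thm-sample}
After deterministic preprocessing which takes time $2^{O(\sqrt n)}$, one can use fair coin flips to draw independent, exactly uniform meanders of order $n$ in expected time $n^{O(1)}$ per sample. The same holds for stamp foldings of size $n$.
\end{thm}

A curve which crosses itself can have total turning zero, so a winding function does not rule out extra components of this type. The method nevertheless applies if we allow signed weights.

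\begin{thm}\label{thm-curves}
Both assertions of Theorem~\ref{thm-count} hold for the number $\sfP_n$ of plane curves.
\end{thm}

These three theorems will be deduced from the following general statement. It requires no exact solvability of the model.

\begin{thm}\label{thm-main}
Fix a local model and a boundary word $w$. Given $n\geq2$ and $\bq$, one can do each of the following.
\begin{enumerate}[(a)]
\item Compute $Z_w(n,\bq)$ in time $2^{O(\sqrt n)}$.
\item Compute $Z_w(n,\bq)$ in polynomial space and time $2^{O(\sqrt n\log n)}$.
\item If all tile and face weights are non-negative and $Z_w(n,\bq)>0$, sample $M\in\cM(w)$ of size $n$ and charge $\bq$ with probability $\wt(M)/Z_w(n,\bq)$. This takes expected time $n^{O(1)}$, after deterministic preprocessing in time $2^{O(\sqrt n)}$.
\end{enumerate}
\end{thm}

\begin{remark}
These results are asymptotic. The constants in our exponents are large, and we have not implemented the algorithms or computed new terms.
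\end{remark}

\subsection{Main ideas of the proof}

The argument has three steps. The first is carried out in Section~\ref{sec-proofs}. The other two make up the proof of Theorem~\ref{thm-main} in Section~\ref{sec-local}.

\medskip\noindent\textbf{Step 1.} We encode meanders by a local model. Two global conditions have to be enforced, since both the line and the loop must be connected. For the line we count marked corners in faces. For the loop we use \textbf{winding}, reduced modulo $3$ so that finitely many colors suffice. After this step a piece of a meander interacts with the rest only through a boundary word.

\medskip\noindent\textbf{Step 2.} Let $k$ be a power of $2$ of order $\sqrt n$. As in Baker's \textbf{layering} method~\cite{Bak94}, we cut a configuration at distances $r,r+k,r+2k,\dots$ from the root. For some residue $r$ only $O(\sqrt n)$ edges are cut. We single out one such residue by choosing its binary digits one at a time. This choice can be verified with $O(\log n)$ counters. Recording the sizes of all $k$ residue classes would instead cost a factor of $\log n$ in the exponent.

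\medskip\noindent\textbf{Step 3.} Each piece between two consecutive cuts has a canonical spanning tree of depth at most $k$. The contour of this tree is generated by a \textbf{stack} with $2^{O(\sqrt n)}$ states, and the remaining edges form a non-crossing matching along the contour. This leads to an unambiguous grammar with $2^{O(\sqrt n)}$ rules, to which standard algorithms apply.

\medskip
The winding statement needed in Step 1 is short enough to prove here. A \textbf{winding labeling} of an arc diagram assigns an element of $\Z/3\Z$ to each end of each arc, so that
\begin{equation}\label{eq-winding}
(\text{value at the right end})-(\text{value at the left end})=
\begin{cases}-1&\text{for an upper arc,}\\ +1&\text{for a lower arc.}\end{cases}
\end{equation}
A \textbf{defect} is a point of $\{1,\dots,n\}$ at which two arcs end with different values.

\begin{prop}[Winding detects loops]\label{prop-winding}
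In any winding labeling, every loop contains a defect. A loop through $m$ points has exactly $3m$ winding labelings with one defect. A path with at least one arc has exactly $3$ winding labelings with no defect.
\end{prop}

\begin{proof}
Traverse an arc in either direction. By~\eqref{eq-winding}, the value changes by $+1$ if the semicircle is traversed counterclockwise and by $-1$ otherwise. In both cases the change is the total curvature of the arc divided by $\pi$. A loop of the diagram is a simple closed $C^1$ curve, so its total curvature is $\pm2\pi$ (Lemma~\ref{lem-hopf}). The changes along its arcs therefore sum to $\pm2$, which is nonzero modulo $3$. Hence the loop contains a defect.

Along a path with no defects, one value determines all of the others. This gives the last assertion. If we cut a loop at one of its $m$ points, we likewise get $3$ labelings with no defect at any other point. In each of them the chosen point is a defect, by the first assertion.
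\end{proof}

\begin{remark}
Proposition~\ref{prop-winding} is a finite state version of the argument of Ang and Gwynne~\cite[Proposition B.1]{AG23}. We use none of their results on SLE or Liouville quantum gravity.
\end{remark}

\section{Preliminaries}

\subsection{Total curvature}

A plane curve is \textbf{regular} if it is $C^1$ and its derivative never vanishes. Its \textbf{total curvature} is the net change of a continuous choice of the argument of its derivative. Reversing the curve changes the sign of the total curvature. We need two classical facts.

\begin{lemma}[Hopf~\cite{Hop35}]\label{lem-hopf}
A simple regular closed curve has total curvature $2\pi$ if it runs counterclockwise, and $-2\pi$ if it runs clockwise.
\end{lemma}

\begin{lemma}[{Whitney~\cite[Theorem 2]{Whi37}}]\label{lem-whitney}
Suppose that the only multiple points of a regular closed curve are $x$ transversal double points. Then its total curvature is $2\pi m$ for an integer $m\equiv x+1\pmod 2$.
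\end{lemma}

\subsection{Budded trees}\label{sec-trees}

A \textbf{budded tree} is a plane tree with additional dangling half-edges, called \textbf{buds}, and with a distinguished root corner. Buds are taken into account when we speak of corners and degrees. The \textbf{depth} $h$ of a vertex is its distance from the root in the tree, and the depth of a half-edge is that of its vertex.

The \textbf{contour} starts in the root corner and turns counterclockwise around each vertex. It steps over a bud whenever it meets one, and follows a tree edge whenever it meets one. It visits every corner and ends in the root corner. We write $a\prec a'$ if it meets the bud $a$ before the bud $a'$.

Given a map with a spanning tree, cut each edge outside the tree into two buds and match these buds with each other. This is a bijection from maps with a spanning tree to budded trees with a perfect matching of the buds which is non-crossing for $\prec$~\cite{Mul67,Ber07}. There is one face for each matched pair, together with the root face. A corner belongs to the face of the innermost pair which encloses it along the contour, and to the root face if no pair encloses it.

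The next lemma picks out one spanning tree in each map. It is a tree of extremal geodesics, of the kind used in the slice decomposition of planar maps~\cite{BG12}. What matters for us is that it is characterized by a condition on one matched pair at a time.

\begin{lemma}\label{lem-tree}
Every map has exactly one spanning tree such that
\begin{equation}\label{eq-tree}
h(a)-h(a')\in\{0,1\}\quad\text{whenever $a\prec a'$ are the two halves of an edge outside the tree.}
\end{equation}
For this tree, $h=\dist$.
\end{lemma}

\begin{proof}
If~\eqref{eq-tree} holds, then $h$ changes by at most $1$ along every edge, so $h=\dist$. We therefore consider only spanning trees with $h=\dist$.

Number the half-edges at each vertex $1,2,\dots$ counterclockwise. At the root we start from the root corner. At any other vertex we start just after the half-edge leading to the parent, which gets no number. The \emph{address} of a vertex is the list of the numbers of the half-edges through which the tree path from the root to that vertex leaves its successive vertices. The address of a numbered half-edge is the address of its vertex followed by its own number. Then $\prec$ is the lexicographic order of addresses.

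Condition~\eqref{eq-tree} is automatic for an edge whose ends have equal depth. Consider an edge outside the tree which consists of a half-edge $a'$ of depth $j$ and a half-edge $a$ at a vertex $v$ of depth $j+1$. For this edge,~\eqref{eq-tree} says that $a\prec a'$. The addresses of $v$ and $a'$ are distinct and have the same length, and the address of $a$ extends that of $v$. So $a\prec a'$ if and only if the address of $v$ is smaller than that of $a'$.

Thus~\eqref{eq-tree} holds if and only if, for every $j$, each vertex $v$ at distance $j+1$ is attached to the tree through the half-edge of smallest address among the half-edges of depth $j$ which lead to $v$. These addresses depend only on the part of the tree of depth at most $j$. Existence and uniqueness follow by induction on $j$.
\end{proof}

\subsection{Weighted grammars}

A \textbf{weighted grammar} consists of a finite set of \textbf{symbols} and a finite set of \textbf{rules} $A\to(B_1,\dots,B_j)$, where $A,B_1,\dots,B_j$ are symbols and $0\le j\le3$. Each rule has an integer weight and a \textbf{degree} in $\Z_{\ge0}^D$ whose first coordinate is $1$.

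A \textbf{derivation} of $A$ is a finite tree, defined recursively as a rule $A\to(B_1,\dots,B_j)$ together with a derivation of each $B_i$. Its weight is the product of the weights of its rules, and its degree is the sum of their degrees. In particular, the first coordinate of the degree counts the rules. Let $G(A,\bfm)$ be the total weight of the derivations of $A$ of degree $\bfm$.

\begin{lemma}\label{lem-grammar}
Let $K,N\ge2$ and $H=K(N+1)^D$. Suppose that the weights of the rules are bounded by a constant, and that symbols and rules are encoded by binary strings of length $\log_2K$. Suppose also that in time $(\log H)^{O(1)}$ one can decide whether a string encodes a rule and, if so, find its symbols, weight and degree. Then, for all symbols $A$ and all $\bfm\in\{0,\dots,N\}^D$, the following hold.
\begin{enumerate}[(a)]
\item $G(A,\bfm)$ can be computed in time $H^{O(1)}$.
\item $G(A,\bfm)$ can be computed in time $H^{O(\log N)}$ and space $(N\log H)^{O(1)}$.
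\item If the weights are non-negative and $G(A,\bfm)>0$, then a derivation of $A$ of degree $\bfm$ can be sampled with probability proportional to its weight in expected time $(N\log H)^{O(1)}$. This uses a table which is built once, in time $H^{O(1)}$.
\end{enumerate}
\end{lemma}

This lemma is standard. We include a proof in Appendix~\ref{sec-grammar-proof}.

\section{Proofs of main theorems}\label{sec-proofs}

In this section we assume Theorem~\ref{thm-main} and deduce Theorems~\ref{thm-count}--\ref{thm-curves}. In Section~\ref{sec-line} we encode arc diagrams by a local model, and in Section~\ref{sec-meanders} we add winding labels to it. Plane curves are treated in Section~\ref{sec-curves}. Whenever we describe a model, the tiles which are not mentioned have weight $0$.

\subsection{Arc diagrams as a local model}\label{sec-line}

The \textbf{line model} has two \emph{red} colors $\re,\ol\re$ and four \emph{blue} colors $\ro^+,\ol{\ro}^+,\ro^-,\ol{\ro}^-$, with the indicated conjugation. Half-edges of color $\ro^+$ or $\ro^-$ are called \emph{opening}. The labels are $\Gamma=\{0,1,2\}$, with addition truncated at $2$, and the face weight is $u(1)=1$ and $u(0)=u(2)=0$. A corner with label $1$ is called \emph{marked}.

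A tile has weight $1$ if it satisfies the following two conditions.
\begin{itemize}
\item In counterclockwise order it has a half-edge of color $\re$, at most one half-edge of color $\ro^+$ or $\ol{\ro}^+$, a half-edge of color $\ol\re$, and at most one half-edge of color $\ro^-$ or $\ol{\ro}^-$.
\item A corner has label $1$ if it lies between the half-edge of color $\re$ and an opening half-edge, and label $0$ otherwise.
\end{itemize}
We use the boundary word $w_*=1\,\re\,1\,\ol\re\,0$, so both corners at the root are marked. A configuration in $\cM(w_*)$ has weight $1$ if all of its tiles are as above and each face has exactly one marked corner. Otherwise it has weight $0$.

An arc diagram of size $n\geq1$ gives a configuration as follows. The vertices are $1,\dots,n$ and $\rho=\infty$, and the root corner lies in the lower half-plane. The segments of $\R$, oriented from left to right, are red edges with initial half $\re$ and final half $\ol\re$. An upper arc is a blue edge with left half $\ro^+$, and a lower arc is a blue edge with left half $\ro^-$. The labels are dictated by the tiles and by $w_*$.

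\begin{lemma}\label{lem-line}
For $n\ge1$, this construction is a bijection from the arc diagrams of size $n$ to the configurations in $\cM(w_*)$ of size $n$ and weight $1$.
\end{lemma}

\begin{proof}
In the configuration of an arc diagram, the face just inside an arc has one marked corner, at the left end of that arc. The two remaining faces have one marked corner each, at $\infty$. So the weight is $1$. The construction is clearly injective.

Conversely, consider a configuration of weight $1$. Each vertex has one half-edge of color $\re$ and one of color $\ol\re$. So the red edges form disjoint oriented cycles which cover all of the vertices. Each blue edge has exactly one opening half, and hence accounts for exactly one marked corner, which is adjacent to it. The only other marked corners are at $\rho$.

Suppose that some red cycle avoids $\rho$. It bounds an open disk not containing $\rho$. Choose such a disk $U$ which is minimal under inclusion. Then $U$ contains no vertex, since the red cycle through such a vertex would bound a smaller disk. The edges in $U$ are therefore $j\ge0$ disjoint blue chords. They divide $U$ into $j+1$ faces, which have only $j$ marked corners in total. This is a contradiction.

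So there is a single red cycle, and we identify it with $\R\cup\{\infty\}$. By the cyclic order in the tiles, the blue edges with superscript $+$ lie above $\R$ and those with superscript $-$ lie below. They form an arc diagram. It remains to see that every arc opens at its left end, or equivalently that its marked corner lies in the face just inside it. The two outer faces already have marked corners at $\rho$, so each outermost arc has its marked corner on the inside. The face inside such an arc then has a marked corner, and the same reasoning applies to the arcs nested directly within it. We conclude by induction on the depth of nesting.
\end{proof}

\subsection{Meanders and stamp foldings via winding}\label{sec-meanders}

\begin{proof}[Proof of Theorems~\ref{thm-count} and~\ref{thm-sample}]
Refine the line model by adding a value $\theta\in\Z/3\Z$ to each blue color, with conjugation
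\[
(\ro^+,\theta)\longleftrightarrow(\ol{\ro}^+,\theta-1),\qquad(\ro^-,\theta)\longleftrightarrow(\ol{\ro}^-,\theta+1).
\]
The weight of a tile does not depend on these values. By Lemma~\ref{lem-line}, the configurations of weight $1$ are now the arc diagrams equipped with a winding labeling. Give each tile a charge in $\Z_{\geq0}^2$. The first coordinate is its number of opening half-edges. The second is $1$ if it has two blue half-edges with different values, and $0$ otherwise. The charge of a configuration is then (number of arcs, number of defects).

An arc diagram of size $2n$ with $2n$ arcs consists entirely of loops. By Proposition~\ref{prop-winding}, it has $6n$ labelings with exactly one defect if it is a meander, and none otherwise. Hence
\begin{equation}\label{eq-meander}
Z_{w_*}\bigl(2n,(2n,1)\bigr)=6n\,\sfM_n .
\end{equation}

Next let $n\ge2$. An arc diagram of size $n$ with $n-1$ arcs either contains a loop or is a single path. By Proposition~\ref{prop-winding}, it has no defect-free labeling in the first case and $3$ in the second. The arcs of a path alternate between the two half-planes. So choosing a single-path diagram and one of its two endpoints is the same as choosing a stamp folding (the order in which the points are visited) and the half-plane of the first arc. There are therefore $\sfS_n$ single-path diagrams, and
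\begin{equation}\label{eq-stamp}
Z_{w_*}\bigl(n,(n-1,0)\bigr)=3\,\sfS_n .
\end{equation}

Parts (a) and (b) of Theorem~\ref{thm-main} now give the assertions about $\sfM_n$ and $\sfS_n$. In each of~\eqref{eq-meander} and~\eqref{eq-stamp}, all contributing diagrams have the same number of labelings. If we sample a configuration using part (c) and forget the labeling, we thus get a uniform meander or a uniform single-path diagram. Reading the path from a uniformly chosen endpoint gives a uniform stamp folding. This proves Theorem~\ref{thm-sample}.

For $\sfM_{n,j}$ we orient the loops and weight their turns, as in Baxter, Kelland and Wu~\cite{BKW76}. Start again from the line model, and add to each blue color a direction, \emph{in} or \emph{out}, which is reversed by conjugation. Keep only the tiles with one incoming and one outgoing blue half-edge. The configurations of weight $1$ and size $2n$ are then the meandric systems with an orientation of each loop. Let the charge of a tile be its number of half-edges of color $(\ro^+,\text{in})$ or $(\ro^-,\text{out})$. The total charge is the number of arcs which are traversed counterclockwise. By Lemma~\ref{lem-hopf}, a loop with $2m$ arcs has $m+1$ such arcs for one orientation and $m-1$ for the other. So in this model
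\[
\sum_{q=0}^{2n}Z_{w_*}(2n,q)\,y^{q}=y^n\sum_{j=1}^n\sfM_{n,j}\,(y+y^{-1})^j .
\]
We compute the left side by Theorem~\ref{thm-main}. The $j$th polynomial $y^n(y+y^{-1})^j$ is monic of degree $n+j$, so we can then read off $\sfM_{n,n},\dots,\sfM_{n,1}$ in polynomial time.
\end{proof}

\subsection{Plane curves}\label{sec-curves}

A plane curve does not come with a line against which winding can be measured. We instead record the turning of each edge, and require consistency around each face. This is a discrete spin structure, similar to a Kasteleyn orientation (compare~\cite{CR07}).

Consider a quartic map. Let $\omega$ be a function from its half-edges to $\Z/8\Z$ which takes opposite values on the two halves of each edge. To the corner which follows the half-edge $a$ counterclockwise, assign the label
\begin{equation}\label{eq-angle}
\omega(a)+1\quad\text{at a non-root vertex},\qquad \omega(a)\quad\text{at the root}.
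\end{equation}
We call $\omega$ \textbf{admissible} if the labels in every face sum to $4$. For an oriented strand $\gamma$, let $\omega(\gamma)$ be the sum of $\omega(a)$ over the half-edges $a$ through which $\gamma$ leaves a vertex. Let $x(\gamma)$ be the number of vertices at which $\gamma$ crosses itself.

\begin{lemma}\label{lem-spin}
A quartic map of size $n$ has exactly $8^n$ admissible functions. For each of them and each oriented strand $\gamma$, we have $\omega(\gamma)\equiv4(x(\gamma)+1)\pmod 8$.
\end{lemma}

\begin{proof}
Draw the map in the plane so that the strands are smooth regular curves which cross at right angles, and every half-edge leaves its vertex parallel to a coordinate axis. Define an integer $\omega_0(a)$ by letting $\frac\pi2\omega_0(a)$ be the total curvature of the edge containing $a$, traversed starting from $a$.

Walk around a face $f$, keeping $f$ on the left. At each corner we turn left by $\pi/2$, or by $0$ at the root. We then leave through the half-edge which this corner follows counterclockwise. Pushing the walk slightly into $f$ and rounding its corners gives a simple regular closed curve. Its total curvature is $\pi/2$ times the sum of the integers~\eqref{eq-angle} for $\omega_0$ over the corners of $f$. By Lemma~\ref{lem-hopf} this sum is $\pm4$. So $\omega_0$, reduced modulo $8$, is admissible.

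A function $\omega$ is therefore admissible if and only if $\omega-\omega_0$ sums to zero around every face. On the sphere the face boundaries generate all cycles. So this happens if and only if $\omega-\omega_0$ is the gradient of a function from the vertices to $\Z/8\Z$. That function is unique if we require it to vanish at $\rho$, which gives the count $8^n$. A gradient sums to zero along $\gamma$, so $\omega(\gamma)\equiv\omega_0(\gamma)$. Finally, $\frac\pi2\omega_0(\gamma)$ is the total curvature of $\gamma$, and we apply Lemma~\ref{lem-whitney}.
\end{proof}

We now cancel the extra strands in the manner of Parisi and Sourlas~\cite{PS80}, by giving each of them two states of weight $1$ and two of weight $-1$. Lemma~\ref{lem-spin} is what makes the sign local.

\begin{proof}[Proof of Theorem~\ref{thm-curves}]
A \emph{dressing} of a quartic map assigns to each strand one of four states: type $1$, type $2$, or one of its two orientations. The strand through the root is required to have type $1$. We encode triples (quartic map, admissible $\omega$, dressing) by a local model.

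A color is a pair in $\Z/8\Z\times\{1,2,\text{in},\text{out}\}$. Conjugation negates the first entry, fixes $1$ and $2$, and exchanges in and out. We take $\Gamma=\Z/8\Z$, and let $u$ be the indicator of $4$. The tiles of nonzero weight have degree $4$ and labels given by~\eqref{eq-angle}, and each pair of opposite half-edges has second entries $\{1,1\}$, $\{2,2\}$ or $\{\text{in},\text{out}\}$. Such a tile has weight $-1$ if both pairs are $\{\text{in},\text{out}\}$, and weight $1$ otherwise. Its charge is the sum of the first entries of its outgoing half-edges, each represented in $\{0,\dots,7\}$. The triples with $n\geq1$ correspond exactly to the configurations of nonzero weight for the $64$ boundary words
\[
w_{\alpha\beta}=0\;(\alpha,1)\;\alpha\;(\beta,1)\;\beta,\qquad\alpha,\beta\in\Z/8\Z .
\]

Consider such a configuration $M$, with oriented strands $\gamma_1,\dots,\gamma_j$ and charge $q$. By Lemma~\ref{lem-spin}, we have $q\equiv4\sum_i(x(\gamma_i)+1)\pmod 8$. Two distinct strands cross an even number of times, so $\wt(M)=(-1)^{\sum_ix(\gamma_i)}$. Hence $q$ is divisible by $4$ and $(-1)^{q/4}\wt(M)=(-1)^j$.

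Now fix the map and $\omega$, and sum over dressings. Each strand which avoids the root contributes a factor of $1+1-1-1=0$. Only the maps with a single strand survive, so
\[
\sum_{\alpha,\beta}\ \sum_{q\in4\Z}(-1)^{q/4}Z_{w_{\alpha\beta}}(n,q)=8^n\,\sfP_n .
\]
Only $0\le q\le14n$ contribute, and Theorem~\ref{thm-main} applies to each term.
\end{proof}

\section{Summing a local model over planar maps}\label{sec-local}

This section contains the proof of Theorem~\ref{thm-main}. In Section~\ref{sec-cut} we cut a configuration along the boundary of a metric ball, and in Section~\ref{sec-residue} we choose the radii so that all cuts are short. In Section~\ref{sec-grammar} we express the resulting decomposition as a grammar. We conclude in Section~\ref{sec-conclude}. The local model is fixed throughout.

\subsection{Cutting along a metric ball}\label{sec-cut}

Let $w=g_0c_1\cdots c_pg_p$ with $p\ge1$. A \textbf{decorated tree} with boundary word $w$ is a budded tree with colors on its half-edges and labels on its corners. We require that the halves of each tree edge have conjugate colors, that non-root vertices have degree at most $\Delta$, and that the colors and labels at the root are given by $w$ as in the definition of $\cM(w)$. Along the contour we regard the root corner as two corners: a first one with label $g_0$ and a last one with label $g_p$.

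\begin{defn}\label{def-skeleton}
Let $r\ge1$. An \textbf{$r$-skeleton} is a decorated tree of depth at most $r$, together with a non-crossing partial matching of its buds, such that the following hold.
\begin{enumerate}[(i)]
\item If $a\prec a'$ are matched, then they have conjugate colors, $h(a)\ge1$, and $h(a)-h(a')\in\{0,1\}$.
\item Each unmatched bud has depth $r$. Unmatched buds are called \textbf{legs}.
\end{enumerate}
\end{defn}

Joining the matched buds of a skeleton gives a map with no self-loop at the root, with legs dangling into its faces. For a face $f$, list in contour order the labels of the corners of $f$ and the colors of the legs in $f$. Replace each run of consecutive labels by its sum. The result is a boundary word $w_f$, the \textbf{face word} of $f$. Its length is the number of legs in $f$.

The next proposition fills in the faces of a skeleton independently, much as holes are filled in the peeling of planar maps~\cite{Bud16}.

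\begin{prop}\label{prop-cut}
Let $|w|\ge1$ and $r\ge1$. There is a bijection between the configurations $M\in\cM(w)$ and the pairs $(S,(M_f))$, where $S$ is an $r$-skeleton with boundary word $w$ and $M_f\in\cM(w_f)$ for each face $f$ of $S$. It has the following properties.
\begin{enumerate}[(a)]
\item The non-root vertices of $M$ are the non-root vertices of $S$ and of the $M_f$, with the same tiles.
\item The faces of $M$ are the faces of the $M_f$, with the same sums of labels.
\item We have $\dist_M(v)=h(v)$ for $v$ in $S$, and $\dist_M(v)=r+\dist_{M_f}(v)$ for each non-root vertex $v$ of $M_f$.
\end{enumerate}
\end{prop}

\begin{proof}
Given $M$, let $B$ be the submap induced by the vertices at distance at most $r$ from $\rho$. It is connected, so its faces are open disks. Distances from $\rho$ are the same in $B$ as in $M$. Take the spanning tree of $B$ given by Lemma~\ref{lem-tree}, and cut the other edges of $B$ into matched buds. At each vertex of $B$, keep as legs the halves of the edges of $M$ which leave $B$. Such edges start at distance exactly $r$, so (ii) holds. Condition (i) follows from~\eqref{eq-tree} and the absence of self-loops at $\rho$. We have obtained an $r$-skeleton $S$.

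For a face $f$ of $B$, collapse the complement of $f$ to a point $\rho_f$. This produces a sphere, in which the part of $M$ inside $f$ forms a graph $M_f$ with the extra vertex $\rho_f$. It is connected because $M$ is, and it has no self-loop at $\rho_f$ because $B$ is induced. The half-edges at $\rho_f$ are the legs in $f$, and their counterclockwise order is the contour order. We root $M_f$ at the corner between the last leg and the first, or at its only corner if there are no legs. Each corner at $\rho_f$ is a union of corners of $S$, and we give it the sum of their labels. Then $M_f\in\cM(w_f)$. Every vertex of $M$ outside $B$ and every face of $M$ lies in exactly one face $f$ of $B$, and is unaffected by the collapse. This gives (a) and (b).

Conversely, let $(S,(M_f))$ be given. Join the matched buds of $S$. For each $f$, remove a small disk around the root of $M_f$ and insert what remains into $f$, replacing the $i$th half-edge at that root by the $i$th leg in $f$. These have the same color, so we obtain a configuration $M\in\cM(w)$.

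Consider the function on the vertices of $M$ which equals $h$ on $S$ and equals $r+\dist_{M_f}$ on the non-root vertices of $M_f$. It vanishes at $\rho$. By (i) and (ii) it changes by at most $1$ along every edge. Every non-root vertex has a neighbor at which it is smaller by $1$. So this function is $\dist_M$, which is (c). In particular, the ball $B$ of $M$ is the map formed by $S$ without its legs. By (i) and the uniqueness in Lemma~\ref{lem-tree}, the spanning tree chosen in $B$ is the tree of $S$. Hence the two constructions are inverse to each other.
\end{proof}

\subsection{Choosing the radii}\label{sec-residue}

Fix $n\ge2$, and let $k=2^s$ satisfy $\sqrt n\le k<2\sqrt n$. For $r\in\{1,\dots,k\}$, we define the \textbf{$r$-decomposition} of a configuration $M\in\cM(w)$ recursively. If $|w|=0$ we do nothing. Otherwise we apply Proposition~\ref{prop-cut} with radius $r$, and then take the $k$-decomposition of each $M_f$. Every skeleton contains a non-root vertex, so the recursion terminates.

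By Proposition~\ref{prop-cut}, each non-root vertex $v$ of $M$ is a non-root vertex of exactly one skeleton of the $r$-decomposition. If this skeleton has radius $r'\in\{r,k\}$ and $v$ has depth $h$ in it, then
\begin{equation}\label{eq-congruence}
\dist_M(v)-r\equiv h-r'\pmod k .
\end{equation}
Likewise, each face $f$ of $M$ corresponds to exactly one of the edgeless configurations at which the recursion stops, and the label of that configuration is $g_f$.

For $0\le i\le s$, define
\[
n_i(M,r)=\#\{v\ne\rho:\dist_M(v)\equiv r\pmod{2^i}\}.
\]
Thus $n_0(M,r)$ is the size of $M$. Let $\varepsilon_i(r)\in\{0,1\}$ be the coefficient of $2^{i-1}$ in the binary expansion of $r$. We say that $M$ \textbf{selects} $r$ if the numbers $n_i=n_i(M,r)$ satisfy
\begin{equation}\label{eq-select}
2n_i+\varepsilon_i(r)\le n_{i-1}\qquad\text{for all }1\le i\le s .
\end{equation}

\begin{lemma}\label{lem-select}
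A configuration $M$ of size $n$ selects exactly one $r\in\{1,\dots,k\}$. For this $r$, every face word in the $r$-decomposition of $M$ has length at most $\Delta k$.
\end{lemma}

\begin{proof}
The $i$th inequality in~\eqref{eq-select} depends only on $r$ modulo $2^i$. A residue class modulo $2^{i-1}$ splits into two classes modulo $2^i$, one with $\varepsilon_i=0$ and one with $\varepsilon_i=1$. Suppose that these contain the distances of $x$ and of $y$ non-root vertices, respectively. Then the $i$th inequality reads $x\le y$ for the first class and $y<x$ for the second. Exactly one of these holds. By induction on $i$, exactly one residue modulo $k$ is selected.

For this residue,~\eqref{eq-select} gives $n_s\le n/k\le k$. By (ii) and~\eqref{eq-congruence}, every leg of every skeleton is attached to one of the vertices counted by $n_s$. Each of these has degree at most $\Delta$, so there are at most $\Delta k$ legs in all.
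\end{proof}

\subsection{A grammar for the decomposition}\label{sec-grammar}

A skeleton may have order $n$ vertices, so we cannot afford to list the skeletons. We generate them one corner at a time instead. Fix an integer $L\ge\Delta k$, and call a boundary word \textbf{short} if its length is at most $L$. For a boundary word $x$ and a label $g$, we write $g+x$ for the word obtained by adding $g$ to the first label of $x$, and $x+g$ for the word obtained by adding $g$ to its last label.

Let $r\in\{1,\dots,k\}$. An \textbf{$r$-stack} is either the empty stack $\emptyset$, or a sequence $(x_0,\dots,x_h)$ of boundary words such that $h\le r$, the word $x_0$ is short, and $|x_j|\le\Delta-1$ for $j\ge1$. We call $h$ its height. The following \textbf{moves} are possible from $(x_0,\dots,x_h)$.
\begin{itemize}
\item If $x_h=g$ has length $0$, an \textbf{ascent} deletes $x_h$.
\item If $x_h=g\,c\,x'$, a \textbf{bud move} replaces $x_h$ by $x'$. It has color $c$ and depth $h$.
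\item If $x_h=g\,c\,x'$ and $h<r$, a \textbf{descent} replaces $x_h$ by $x'$ and appends any boundary word $y$ with $|y|\le\Delta-1$. Its tile is the cyclic word $\ol c\,y$.
\end{itemize}
In each case the \textbf{label} of the move is $g$.

\begin{lemma}\label{lem-stack}
Let $w$ be short with $|w|\ge1$. The sequences of moves of $r$-stacks from $(w)$ to $\emptyset$ are in bijection with the decorated trees of depth at most $r$ with boundary word $w$. The labels of the moves are the labels of the corners, in contour order. The bud moves correspond to the buds, with the same order, colors and depths. The descents to height $h$ correspond to the vertices of depth $h\geq1$, with the same tiles.
\end{lemma}

\begin{proof}
Follow the contour of a decorated tree. When it is in a corner at a vertex $v$ of depth $h$, let $x_j$ for $0\leq j\le h$ list the corners and half-edges which remain to be passed at the ancestor of $v$ of depth $j$. We include the current corner, and omit the half-edges leading to parents. On leaving the current corner, the contour steps over a bud, or goes to a child, or returns to the parent (at the root, it stops). These three events change the stack by a bud move, a descent and an ascent, respectively. Conversely, a sequence of moves from $(w)$ to $\emptyset$ builds a unique decorated tree in depth-first order, since each descent specifies all colors and labels at the new vertex.
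\end{proof}

We now define a weighted grammar. Its symbols are $F_r(w)$ and $X_r(\sigma,\tau,x)$, where $r\in\{1,\dots,k\}$, the words $w$ and $x$ are short, and $\sigma$ and $\tau$ are $r$-stacks. The first will generate configurations, and the second will generate portions of the contour of a skeleton. The rules are all instances of the following in which every boundary word that appears is short.
\begin{enumerate}[(R1)]
\item $F_r(g)\to()$, for each $g\in\Gamma$, viewed as a word of length $0$.
\item $F_r(w)\to\bigl(X_r((w),\emptyset,x),\,F_k(x)\bigr)$, for $|w|\ge1$.
\item $X_r(\sigma,\sigma,0)\to()$.
\item $X_r(\sigma,\tau,g+x)\to\bigl(X_r(\sigma',\tau,x)\bigr)$, for each ascent or descent from $\sigma$ to $\sigma'$ with label $g$.
\item $X_r(\sigma,\tau,g\,c\,x)\to\bigl(X_r(\sigma',\tau,x)\bigr)$, for each bud move from $\sigma$ to $\sigma'$ with label $g$, color $c$ and depth $r$.
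\item $X_r(\sigma,\tau,g+x)\to\bigl(X_r(\sigma_1,\sigma_2,y),\,F_k(y+g'),\,X_r(\sigma_3,\tau,x)\bigr)$, for each bud move $a$ from $\sigma$ to $\sigma_1$ with label $g$ and each bud move $a'$ from $\sigma_2$ to $\sigma_3$ with label $g'$, such that the colors and depths of $a$ and $a'$ satisfy Definition~\ref{def-skeleton}(i).
\end{enumerate}
Degrees lie in $\Z_{\ge0}\times\Z_{\ge0}^{s+1}\times\Z_{\ge0}^b$. For a descent to height $h$ with tile $t$, rule (R4) has weight $\wt(t)$ and degree
\begin{equation}\label{eq-degree}
\Bigl(1,\ \bigl(\mathbf 1\{h\equiv r \bmod 2^i\}\bigr)_{0\le i\le s},\ \bq(t)\Bigr).
\end{equation}
Rule (R1) has weight $u(g)$. All other weights are $1$, and all other degrees are $(1,0,\dots,0)$.

\begin{prop}\label{prop-grammar}
Let $w$ be short and $r\in\{1,\dots,k\}$. The derivations of $F_r(w)$ are in bijection with the configurations $M\in\cM(w)$ such that all face words in the $r$-decomposition of $M$ are short. The derivation corresponding to $M$ has weight $\wt(M)$ and degree
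\[
\bigl(\ell,\ n_0(M,r),\dots,n_s(M,r),\ \bq(M)\bigr).
\]
If $M$ has size $m$ and has $E$ edges, then $\ell\le5m+4E+1$.
\end{prop}

\begin{proof}
A \emph{segment} from $\sigma$ to $\tau$ is a finite sequence of moves of $r$-stacks leading from $\sigma$ to $\tau$, together with a non-crossing partial matching of its bud moves which satisfies (i) and (ii) of Definition~\ref{def-skeleton}. We again call the unmatched bud moves legs. A matched pair \emph{encloses} the labels and legs of the moves strictly between its two moves, and also the label of its second move. (The label of a move belongs to the corner just before the move.) Assign each label and each leg to the innermost pair enclosing it, if there is one.

List in order the labels and leg colors assigned to a pair, and add up consecutive labels. We call the result the \emph{inner word} of the pair. The \emph{outer word} of the segment is obtained in the same way from the unassigned labels and legs, followed by a final label $0$. By Lemma~\ref{lem-stack} and the description of faces in Section~\ref{sec-trees}, for $|w|\geq1$ the segments from $(w)$ to $\emptyset$ are exactly the $r$-skeletons with boundary word $w$. The outer word is the word of the root face, and the inner words are the words of the other faces.

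Every segment is of exactly one of the following four kinds.
\begin{itemize}
\item It is empty. Then $\sigma=\tau$ and the outer word is $0$.
\item It is an ascent or descent with label $g$, followed by a segment with outer word $x$. Its outer word is $g+x$.
\item It is a leg with label $g$ and color $c$, followed by a segment with outer word $x$. Its outer word is $g\,c\,x$.
\item Its first move, with label $g$, is matched to a later move, with label $g'$. As the matching is non-crossing, the moves between these two form a segment, with some outer word $y$, and the moves after them form a segment, with some outer word $x$. The inner word of the pair is $y+g'$, and the outer word of the whole segment is $g+x$.
\end{itemize}
In each case the parts are determined by the segment, and any parts of the stated form combine to a segment. If the outer word and all inner words of the segment are short, then the same holds for its parts. The four cases are the rules (R3)--(R6). By induction on the number of moves, a derivation of $X_r(\sigma,\tau,x)$ is therefore the same thing as a segment from $\sigma$ to $\tau$ with outer word $x$ and short inner words, together with a derivation of $F_k(z)$ for the inner word $z$ of each matched pair.

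By (R2), it follows that for $|w|\ge1$ a derivation of $F_r(w)$ is an $r$-skeleton with boundary word $w$ and short face words, together with a derivation of $F_k(w_f)$ for each face $f$. For $|w|=0$ there is exactly one derivation, namely (R1). This is the recursion which defines the $r$-decomposition. Proposition~\ref{prop-cut} and induction on the number of skeletons give the bijection.

The derivation of $M$ contains one descent for each non-root vertex $v$, with tile $t_v$. It contains one rule (R1) for each face $f$, with label $g_f$. So its weight is $\wt(M)$ by~\eqref{eq-weight}. The formula for its degree follows from~\eqref{eq-congruence} and~\eqref{eq-degree}.

It remains to count the rules. The configuration $M$ has at most $E+1$ faces, which bounds the uses of (R1). There are at most $m$ skeletons, which bounds the uses of (R2). Rule (R4) is used twice for each non-root vertex and once more for each skeleton, so at most $3m$ times. Each edge of $M$ gives at most one leg and at most one matched pair, so (R5) and (R6) are each used at most $E$ times. Finally, (R3) is used once for each use of (R2) or (R6). The total is at most $5m+4E+1$.
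\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}\label{sec-conclude}

Take $L=\max(\Delta k,|w|)$. A configuration in $\cM(w)$ of size $n$ has at most $(\Delta n+|w|)/2$ edges. By Proposition~\ref{prop-grammar}, we can thus choose $N=O(n)$ which bounds every coordinate of the degree of any derivation of such a configuration. We may assume that the entries of $\bq$ are at most $N$. We claim that
\begin{equation}\label{eq-final}
Z_w(n,\bq)=\sum_{r=1}^k\ \sum_{\ell=1}^N\ \sum_{n_0,\dots,n_s}G\bigl(F_r(w),(\ell,n_0,\dots,n_s,\bq)\bigr),
\end{equation}
where the inner sum is over non-negative integers which satisfy $n_0=n$ and~\eqref{eq-select}.

Indeed, by Proposition~\ref{prop-grammar} the right side is the sum of $\wt(M)$ over the pairs $(M,r)$ such that $M\in\cM(w)$ has size $n$ and charge $\bq$, $M$ selects $r$, and all face words in the $r$-decomposition of $M$ are short. By Lemma~\ref{lem-select}, each $M$ selects exactly one $r$, and the last condition is then automatic. This proves~\eqref{eq-final}.

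A short word can be encoded with $O(L)$ bits and a stack with $O(L+k)$ bits. A symbol or a rule is specified by its type, the number $r$, at most five stacks and at most two short words. So the encoding has length $O(\sqrt n)$, and it can be checked and decoded in polynomial time. Lemma~\ref{lem-grammar} applies with $K=2^{\Theta(\sqrt n)}$ and $D=s+b+2=O(\log n)$, and hence with
\[
H=K(N+1)^D=2^{O(\sqrt n+\log^2n)}=2^{O(\sqrt n)} .
\]
The sum~\eqref{eq-final} has $2^{O(\log^2n)}$ terms, whose indices can be listed in polynomial space. Parts (a) and (b) of the theorem follow from parts (a) and (b) of Lemma~\ref{lem-grammar}.

For part (c), we also store the partial sums of~\eqref{eq-final} during preprocessing. To draw a sample, we choose a term with probability proportional to its value, by binary search. We then sample a derivation contributing to that term using Lemma~\ref{lem-grammar}(c). The derivation has $O(n)$ rules, and the corresponding configuration can be assembled in polynomial time by Lemma~\ref{lem-stack} and Proposition~\ref{prop-cut}. Each $M$ occurs exactly once in~\eqref{eq-final}, so it is returned with probability $\wt(M)/Z_w(n,\bq)$. \qed

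\section{Open problems}

Our results leave open the strongest form of the question in~\cite[Section 6]{Slo02}.

\begin{prob}\label{prob-poly}
Can $\sfM_n$ or $\sfS_n$ be computed in polynomial time, or at least in time $2^{o(\sqrt n)}$?
\end{prob}

An exact count must include every meander, however large its separators are. Typical meanders are expected to be fractal~\cite{BGS22}, and may have much smaller separators than a square grid of the same size.

\begin{prob}
Is there a $\delta>0$ such that approximately uniform meanders of order $n$ can be sampled in total time $2^{O(n^{1/2-\delta})}$?
\end{prob}

In Lemma~\ref{lem-grammar}(b) we pay for cuts of length $\sqrt n$ at every level of the recursion, even when the pieces have become small.

\begin{prob}
Can time $2^{O(\sqrt n)}$ and polynomial space be achieved simultaneously in Theorem~\ref{thm-main}?
\end{prob}

The model of Section~\ref{sec-curves} has signed weights, so Theorem~\ref{thm-main}(c) does not apply to it.

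\begin{prob}
Does Theorem~\ref{thm-sample} hold for plane curves?
\end{prob}

\appendix

\section{Algorithms for weighted grammars}\label{sec-grammar-proof}

Parts (a) and (c) of Lemma~\ref{lem-grammar} are the recursive method of counting and sampling; see~\cite{FZV94}. Part (b) is the usual balancing of derivation trees, as in~\cite{VSBR83}.

\begin{proof}[Proof of Lemma~\ref{lem-grammar}]
A derivation is determined by the list of its rules in depth-first order. So all of the integers below have $O(N\log H)$ bits. We call the number of rules in a derivation its \emph{size}.

(a) Splitting off the first rule gives
\begin{equation}\label{eq-recursion}
G(A,\bfm)=\sum_{R\,:\,A\to(B_1,\dots,B_j)}\wt(R)\sum_{\bfm_1+\dots+\bfm_j=\bfm-\deg R}\ \prod_{i=1}^jG(B_i,\bfm_i).
\end{equation}
The first coordinate of each $\bfm_i$ is smaller than that of $\bfm$. We can therefore tabulate $G$ in order of increasing size. There are at most $H$ entries, and each is a sum of at most $H^3$ terms.

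(c) For each entry, store the partial sums of~\eqref{eq-recursion}. To sample, draw a uniform integer in $\{1,\dots,G(A,\bfm)\}$ by rejection from fair bits, and find the corresponding term by binary search. Then sample the derivations of $B_1,\dots,B_j$ independently in the same way. At most $N$ such choices are made.

(b) A \emph{context} from $A$ to $B$ is defined like a derivation of $A$, except that one occurrence of $B$, the \emph{hole}, is left unexpanded. Let $G(A,B,\bfm)$ be the total weight of the contexts of degree $\bfm$. There are no derivations of size $0$. The only context of size $0$ is the bare hole, for which $A=B$, the weight is $1$ and the degree is $0$.

In a derivation of size $\ell\ge1$, the rules whose subtrees have size greater than $\ell/2$ form a path starting at the top. Remove the last rule on this path. What remains is one context and at most three derivations, each of size at most $\ell/2$.

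In a context of size $\ell\ge1$, follow the path from the top to the hole, and remove the last rule on it whose subtree has size greater than $\ell/2$. What remains is two contexts of size at most $\ell/2$ and at most two derivations of size less than $\ell$.

In both cases the removed rule is characterized by inequalities among the sizes of the pieces. So $G(A,\bfm)$ and $G(A,B,\bfm)$ are each a sum of $H^{O(1)}$ terms. A term is indexed by the removed rule, the degrees of the pieces and, for a context, the child which leads to the hole. It equals the weight of the rule times at most four values of $G$. We evaluate these sums recursively, without storing a table. The size is at least halved in every two levels of the recursion, so the depth is $O(\log N)$. This gives the stated bounds on time and space.
\end{proof}

\end{document}
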